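\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{problem}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\m{\mathbf m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\title[Immersions of unordered configuration spaces]{Euler classes and immersions of unordered configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C_n(M)$ be the space of unordered configurations of $n$ points in a manifold of dimension $d$, and let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We bound from below the height of the tautological class in the complex cobordism algebra of the projectivized tangent bundle of $C_n(M)$. For $M=\R^d$ and $n$ fixed, the bound is exact up to $O(\log d)$. There are two main consequences:

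-- the space $C_n(M)$ has no immersion in dimension less than $(2n-\alpha(n))d-O(\log d)$, whereas $C_n(\R^d)$ immerses in dimension $(2n-\alpha(n))d+1$;

-- a $k$-regular map $\R^d\to\R^N$ requires $N\geq (k-\alpha(k))d-O(\log d)$. When $k$ is a power of $2$, this solves Borsuk's interpolation problem up to a logarithmic term, in all dimensions $d$.

The proof uses a Morava $E$-theory whose height depends on $n$, together with the regularity of Drinfeld's ring of level structures.
\end{abstract}

\maketitle

Let $M$ be a manifold of dimension $d\geq 2$. We write $F(M,n)$ for the space of $n$-tuples of distinct points of $M$ and
$$C_n(M)=F(M,n)/\Sigma_n$$
for the space of \emph{unordered configurations}, a manifold of dimension $nd$. Throughout, $\alpha(n)$ is the number of ones in the binary expansion of $n$, and logarithms are in base $2$.

Y.~F\'elix and D.~Tanr\'e \cite{FT} study the products in $H^*(C_n(M))$ over a field in which $n!$ is invertible, and they ask for the rational algebra in general. We are concerned here with products at the prime $2$, which their transfer excludes. The classical geometric applications of configuration spaces live at this prime. They ask for the \emph{height} of a class, that is, for its last non-zero power. Non-immersion theorems are of this kind, and so are the known obstructions to interpolation in several variables.

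Mod $2$ cohomology gives good answers only in special dimensions. For instance, when $d$ is a power of $2$, every class of positive degree in $H^*(C_n(\R^d);\F_2)$ has trivial $d$-th power \cite{BCLZ}. The tangent bundle of $C_n(\R^d)$ is the sum of $d$ copies of one bundle, so all its Stiefel--Whitney classes vanish. We show that complex cobordism gives the right answer in \emph{every} dimension, up to a logarithmic error.

For $M$ smooth, let $P_n(M)$ be the projectivized tangent bundle of $C_n(M)$. Let $x\in MU^2(P_n(M))$ be the Euler class of the complexification of the tautological line bundle.

\begin{theorem}\label{thm:height}
For each $n\geq 1$ there is a constant $c_n$ such that, for every smooth manifold $M$ of dimension $d\geq2$,
$$x^N\neq 0\quad\text{if}\quad 2N\leq (2n-\alpha(n))\,d-c_n\log d\,.$$
For $M=\R^d$, one has $x^N=0$ if $2N>(2n-\alpha(n))\,d$.
\end{theorem}

The same constants $c_n$ serve in the statements below. A \emph{topological immersion} is a continuous, locally injective map.

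\begin{theorem}\label{thm:immersion}
Let $n\geq 1$ and $d\geq 2$.

1) If $M$ is a topological manifold of dimension $d$ and $C_n(M)$ has a topological immersion in $\R^N$, then
$$N>(2n-\alpha(n))\,d-c_n\log d\,.$$

2) The manifold $C_n(\R^d)$ has a smooth immersion in $\R^{(2n-\alpha(n))d+1}$.
\end{theorem}

Thus, for each $n$, the immersion dimension of $C_n(\R^d)$ is $(2n-\alpha(n))d+O(\log d)$. When $n=2$, we have $C_2(\R^d)\cong\R^{d+1}\times P^{d-1}(\R)$. The first assertion is then, with a less precise constant, the non-immersion theorem of D.~Davis for real projective spaces \cite{Da}. The same case shows that the logarithm cannot be removed: for $d=2^t$, the space $P^{d-1}(\R)$ immerses in $\R^{2d-2-t}$ by \cite{Co}.

Our second application concerns a problem raised by K.~Borsuk \cite{Bo}. A continuous map $f\colon M\to\R^N$ is \emph{$k$-regular} if it sends any $k$ distinct points to linearly independent vectors. Equivalently, linear combinations of the components of $f$ interpolate arbitrary values at any $k$ points. Let $N(d,k)$ be the least $N$ for which there is a $k$-regular map $\R^d\to\R^N$. J.~Buczy\'nski, T.~Januszkiewicz, J.~Jelisiejew and M.~Micha{\l}ek \cite{BJJM} proved that
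\begin{equation}\label{eq:upper}
N(d,k)\leq (k-1)(d+1)\qquad (k\geq2).
\end{equation}
In the other direction, F.~Cohen and D.~Handel \cite{CH} for $d=2$, and M.~Chisholm \cite{Ch} for $d$ a power of $2$, obtained
\begin{equation}\label{eq:chisholm}
N(d,k)\geq (k-\alpha(k))\,d+\alpha(k)\,.
\end{equation}
This inequality was stated for all $d$ in \cite{BLZ}, but the proof relied on an incorrect result. P.~Blagojevi\'c, F.~Cohen, M.~Crabb, W.~L\"uck and G.~Ziegler \cite{BCCLZ} replaced it by weaker bounds. For $d$ just below a power of $2$, these are roughly half of \eqref{eq:chisholm}. For $k=4$, F.~Frick and M.~Harrison \cite{FH} related the problem to nonsingular bilinear maps. We recover \eqref{eq:chisholm} for all $d$, up to a logarithm.

\begin{theorem}\label{thm:regular}
Let $k\geq2$. If a manifold of dimension $d\geq 2$ has a $k$-regular map to $\R^N$, then
$$N>(k-\alpha(k))\,d-c_{\lfloor k/2\rfloor}\log d\,.$$
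In particular, if $k$ is a power of $2$, then $N(d,k)=(k-1)\,d+O(\log d)$ as $d\to\infty$.
\end{theorem}

Three related embedding problems obey the same bound.

\begin{theorem}\label{thm:others}
Let $M$ be a manifold of dimension $d\geq2$. One has $N>(2n-\alpha(n))d-c_n\log d$ in each of the following cases:
\begin{itemize}
\item[---] there is a continuous injection of the symmetric product $M^n/\Sigma_n$ in $\R^N$;
\item[---] $M$ has an \emph{$n$-neighborly} embedding in $\R^N$: for any $n$ points of $M$, some affine function vanishes at these points and is positive on the rest of $M$;
\item[---] $M$ has a smooth \emph{$n$-skew} embedding in $\R^N$: the tangent spaces at any $n$ distinct points are affinely independent.
\end{itemize}
If $n$ is a power of $2$, the least $N$ for which $(\R^d)^n/\Sigma_n$ injects continuously in $\R^N$ is $(2n-1)d+O(\log d)$.
\end{theorem}

For earlier bounds on neighborly embeddings (Perles's problem) see \cite{KW,Va}, and for skew embeddings see \cite{BCCLZ}.

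Let us describe the proof and its sources. We test the class $x$ on a product of spheres, the space of epicycles, which goes back to N.~H.~V.~Hung \cite{Hu} and is also used in \cite{BCCLZ}. The computation leads to products of binomial coefficients. These are usually even, which is why mod $2$ cohomology fails, but their $2$-adic valuation is only $O(\log d)$. For projective spaces, L.~Astey \cite{As} and D.~Davis \cite{Da} exploited such coefficients by means of Brown--Peterson theory. In our case the symmetry group is elementary abelian of arbitrarily large rank $r$. As the work of D.~Johnson and S.~Wilson \cite{JW} suggests, one should then use a theory of height $r$. The new point is to compute in Drinfeld's ring of level structures. This ring is regular and $2$ is not zero in it, so that a factor $2^h$ costs only $O(h)$ in degree. Moreover, our Euler classes satisfy in it a tower of quadratic equations with integer coefficients.

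We determine the height of one class and not the whole algebra, and our estimates are useful only when $d$ is large compared with $n$. This leaves two questions.

\begin{problem}
Does $N(d,k)/d$ tend to $k-\alpha(k)$ for every $k$?
\end{problem}

By Theorem~\ref{thm:regular}, the answer is yes for powers of $2$. It is also yes for $k=3$, because $y\mapsto(1,y,|y|^2)$ is $3$-regular. In general, what is missing is a construction improving \eqref{eq:upper}.

\begin{problem}
Can the constant $c_n$ be chosen linear in $n$?
\end{problem}

Section~\ref{sec:E} contains the facts on equivariant Morava $E$-theory that we need. In Section~\ref{sec:epicycles}, we introduce the space of epicycles and reduce its study to a question of ideal membership. This question is settled in Section~\ref{sec:height}. Section~\ref{sec:immersion} gives the proofs of Theorems~\ref{thm:height} and~\ref{thm:immersion}, and Section~\ref{sec:regular} those of Theorems~\ref{thm:regular} and~\ref{thm:others}.

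\section{Equivariant Morava $E$-theory}\label{sec:E}

Let $G$ be an elementary abelian $2$-group of rank $r\geq1$, and let $G^*$ be its group of characters, with values in $\{\pm1\}$. Let $E$ be the Morava $E$-theory of height $r$ at the prime $2$, with $E^0=\Z_2[[u_1,\ldots,u_{r-1}]]$. It is complex oriented and $2$-periodic. We place Euler classes in degree $0$ and write $+_F$ for the formal group law. For a $G$-space $X$, set
$$E^*_G(X)=E^*(EG\times_GX)\,,\qquad R=E^0(BG)\,.$$

For a real representation $U$, we denote by $e(U)\in R$ the Euler class of $U\otimes\C$, and we put $x_\chi=e(\chi)$ for $\chi\in G^*$. Then $e(U\oplus U')=e(U)e(U')$ and $x_{\chi\chi'}=x_\chi+_Fx_{\chi'}$.

Let $\chi_1,\ldots,\chi_r$ be a basis of $G^*$. By \cite[Section 5]{HKR}, $E^*(BG)$ is concentrated in even degrees, and
$$R=E^0[[x_{\chi_1},\ldots,x_{\chi_r}]]/([2](x_{\chi_1}),\ldots,[2](x_{\chi_r}))$$
is free of finite rank over $E^0$. This ring classifies the homomorphisms from $G^*$ to the formal group of $E$. Let $D$ be the quotient of $R$ that classifies level structures. We use the same letter for an element of $R$ and its image in $D$.

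\begin{proposition}\label{prop:drinfeld}
1) The ring $D$ is finite and flat over $E^0$. It is a complete regular local ring of dimension $r$, with residue field $\F_2$, and $x_{\chi_1},\ldots,x_{\chi_r}$ is a regular system of parameters.

2) There is an element $\omega\in R$ which is not zero in $D$ and annihilates the kernel of $R\to D$.
\end{proposition}

\begin{proof}
The first assertion is Drinfeld's theorem \cite[Proposition 4.3]{Dr}; see also \cite{St}.

For the second, $R$ is the ring of a finite flat commutative group scheme whose order is a power of $2$. So $R[1/2]$ is \'etale over $E^0[1/2]$, and $R$ is reduced. Since $D$ is a domain of the same dimension as $R$, the kernel of $R\to D$ is a minimal prime. Choose $\omega$ outside it and inside all the other minimal primes.
\end{proof}

The graded ring $\gr D$ of the maximal ideal is a polynomial algebra over $\F_2$. A non-zero element $y\in D$ has an \emph{order} $\ord(y)$ and a \emph{leading form} $\bar y\in\gr D$ of that degree, and $\overline{yy'}=\bar y\,\bar y'$. The classes of the $x_\chi$ in degree one identify $G^*$ with the space of linear forms. In particular, the $x_\chi$ are distinct in $D$, and non-zero for $\chi\neq1$. By flatness, $2$ is a non-zero element of the maximal ideal.

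We first compare the equivariant cohomology of a product of spheres with a quotient of $D$.

\begin{lemma}\label{lem:gysin}
Let $U_1,\ldots,U_r$ be real representations of $G$ and $m_1,\ldots,m_r$ positive integers. Suppose that the elements $f_j=e(U_j)^{m_j}$ form a regular sequence in $D$, and let $T=\prod_jS(U_j\otimes\C^{m_j})$. If $y\in R$ vanishes in $E^0_G(T)$, then
$$\omega^{3^r}y\in(f_1,\ldots,f_r)D\,.$$
\end{lemma}

\begin{proof}
Let $A^*_j$ be the $E^*_G$-cohomology of the product of the first $j$ spheres, and let $D_j=D/(f_1,\ldots,f_j)$. The classes $f_1,\ldots,f_j$ vanish in $A^0_j$. So, by the choice of $\omega$,
\begin{equation}\label{eq:converse}
\text{if $y\in R$ vanishes in $D_j$, then $\omega y$ vanishes in $A_j^0$.}
\end{equation}
We prove by induction on $j$ the following properties, with $L=(3^j-1)/2$:
\begin{itemize}
\item[(a)] $\omega^LA_j^1=0$;
\item[(b)] $\omega^LA^0_j$ is contained in the image of $R$;
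\item[(c)] if $y\in R$ vanishes in $A_j^0$, then $\omega^Ly$ vanishes in $D_j$.
\end{itemize}
They hold for $j=0$. Assume them for $j$ and write $f=f_{j+1}$. We must obtain them for $j+1$, with the exponent $3L+1$. The Gysin sequence reads
$$A^0_j\xrightarrow{f}A_j^0\to A^0_{j+1}\to A^1_j\xrightarrow{f}A^1_j\to A^1_{j+1}\to A^0_j\xrightarrow{f}A^0_j\,.$$
By (a) and (b), $\omega^{2L}A^0_{j+1}$ is contained in the image of $R$.

Suppose that $y\in R$ vanishes in $A^0_{j+1}$. Then $y=fs$ in $A^0_j$, and $\omega^Ls$ is the image of some $y'\in R$. Property (c), applied to $\omega^Ly-fy'$, shows that $\omega^{2L}y$ vanishes in $D_{j+1}$.

Finally, let $s\in A^0_j$ satisfy $fs=0$, and again lift $\omega^Ls$ to $y'\in R$. By (c), $\omega^Lfy'$ vanishes in $D_j$. As $f$ is not a zero divisor in $D_j$, so does $\omega^Ly'$. Then \eqref{eq:converse} gives $\omega^{2L+1}s=0$. Together with (a), this shows that $\omega^{3L+1}A^1_{j+1}=0$.
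\end{proof}

For a subgroup $W\subset G^*$ and a character $\chi$, write $e(\chi W)=\prod_{w\in W}x_{\chi w}$. The next lemma replaces the formal group law by an ordinary subtraction.

\begin{lemma}\label{lem:difference}
For any characters $\sigma$ and $t$, the element $e(\sigma tW)$ of $D$ is a unit multiple of $e(\sigma W)-e(tW)$.
\end{lemma}

\begin{proof}
Consider $\Psi(Y)=\prod_{w\in W}(Y+_Fx_w)\in D[[Y]]$. The series $\Psi(Y)-e(tW)$ is congruent to $Y^{|W|}$ modulo the maximal ideal. It vanishes at the $|W|$ distinct elements $x_{tw}$ of the domain $D$. By the Weierstrass preparation theorem, it is a unit multiple of $\prod_w(Y-x_{tw})$.

Now substitute $Y=x_\sigma$. We have $\Psi(x_\sigma)=e(\sigma W)$, and $x_\sigma-x_{tw}$ is a unit multiple of $x_\sigma-_Fx_{tw}=x_{\sigma tw}$.
\end{proof}

The last lemma of this section measures the cost of a power of $2$.

\begin{lemma}\label{lem:leading}
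Let $Z_1,\ldots,Z_r$ be elements of the maximal ideal of $D$ whose leading forms are a regular sequence in $\gr D$. Let $\Phi\in\Z[Y_1,\ldots,Y_r]$ be homogeneous for the weights $\deg Y_j=\ord(Z_j)$. Suppose that
$$\Phi\equiv 2^h\,Y_1^{\gamma_1}\cdots Y_r^{\gamma_r}\quad\text{modulo}\quad(2^{h+1},Y_1^{\gamma_1+\rho},\ldots,Y_r^{\gamma_r+\rho})\,.$$
If $\eta\in D$ is non-zero and $\ord(\eta)+h\ord(2)<\rho$, then
$$\eta\,\Phi(Z)\notin(Z_1^{\gamma_1+\rho},\ldots,Z_r^{\gamma_r+\rho})\,.$$
\end{lemma}

\begin{proof}
We may delete from $\Phi$ the monomials divisible by some $Y_j^{\gamma_j+\rho}$. What remains is $2^h(Y^\gamma+2\Phi')$, with $\Phi'$ homogeneous of the same degree as $Y^\gamma$. The order of $2\Phi'(Z)$ exceeds that of $Z^\gamma$. Therefore the leading form of $\eta\,\Phi(Z)$ is $\bar\eta\,\bar2^{\,h}\bar Z^\gamma$.

Suppose that $\eta\,\Phi(Z)$ belongs to the ideal of the statement. The leading forms of the generators of this ideal are a regular sequence, so they generate the leading forms of all its elements \cite{VV}. Hence $\bar\eta\,\bar2^{\,h}\bar Z^\gamma\in(\bar Z_1^{\gamma_1+\rho},\ldots,\bar Z_r^{\gamma_r+\rho})$. Since $\gr D$ is free over $\F_2[\bar Z_1,\ldots,\bar Z_r]$, we get
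$$\bar\eta\,\bar2^{\,h}\in(\bar Z_1^{\rho},\ldots,\bar Z_r^{\rho})\,.$$
This is impossible for a non-zero form of degree less than $\rho$.
\end{proof}

\section{The space of epicycles}\label{sec:epicycles}

From now on $n$ is fixed. Write $n=\sum_l2^{a_l}$ with distinct exponents, so that there are $\alpha(n)$ terms, and let $a=\max_la_l$. Put
$$V_l=(\Z/2)^{a_l}\,,\qquad V=\prod_lV_l\,,\qquad\Omega=\coprod_lV_l\,,\qquad G=V\times\Z/2\,.$$
The set $\Omega$ has $n$ elements, and $V$ acts on it by translations. We apply Section~\ref{sec:E} to the group $G$, of rank $r=1+\sum_la_l$. Let $\sigma$ be the non-trivial character of the last factor. We abbreviate $x_\sigma$ to $x$.

Let $I$ be the set of the $r-1$ pairs $v=(l,i)$ with $1\leq i\leq a_l$. Choose a basis $t_{l,1},\ldots,t_{l,a_l}$ of $V_l^*$. For $0\leq i\leq a_l$, let $W_{l,i}$ be the subgroup generated by the $t_{l,j}$ with $j>i$. We consider the following real representations of $G$:
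\begin{itemize}
\item[---] for $(l,i)\in I$, the subspace $U_{l,i}\subset\R^{V_l}$ spanned by the characters in the coset $t_{l,i}W_{l,i}$. Its elements are the products of $t_{l,i}$ by a function of the $t_{l,j}$, $j>i$, and its dimension is $w_{l,i}=2^{a_l-i}$;
\item[---] the representation $U_0=\R^\Omega\otimes\sigma$.
\end{itemize}

Let $\m=(m_0,(m_v)_{v\in I})$ be a family of positive integers, all at most $d/2$. We regard $\C^{m_0}$ and each $\C^{m_v}$ as subspaces of $\R^d$, and we set
$$T(\m)=S(U_0\otimes\C^{m_0})\times\prod_{v\in I}S(U_v\otimes\C^{m_v})\,.$$
A point $u$ of $T(\m)$ consists of functions $u_0\colon\Omega\to\R^d$ and $u_{l,i}\colon V_l\to\R^d$. We normalize the spheres by asking that the mean value of the square norm of each function be $1$. The \emph{space of epicycles} is the closed $G$-submanifold
$$X(\m)=\{\,u\in T(\m)\ :\ |u_{l,i}(g)|=1\ \text{for all $(l,i)\in I$ and $g\in V_l$}\,\}\,.$$
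It is a product of spheres.

Choose points $b_l\in\R^d$ far from one another. For $u\in X(\m)$, define $p_u\colon\Omega\to\R^d$ by
$$p_u(g)=b_l+\sum_{i=1}^{a_l}3^i\,u_{l,i}(g)\qquad(g\in V_l)\,.$$
\emph{The map $p_u$ is injective.} Indeed, let $g\neq g'$ be in $V_l$, and let $i$ be the largest index with $t_{l,i}(g)\neq t_{l,i}(g')$. Then $u_{l,j}(g)=u_{l,j}(g')$ for $j>i$, and $u_{l,i}(g)=-u_{l,i}(g')$. Thus
$$|p_u(g)-p_u(g')|\geq2\cdot3^i-2\sum_{1\leq j<i}3^j>0\,.$$

The image of $p_u$ is a point $[p_u]$ of $C_n(\R^d)$, and $u_0$ is a non-zero tangent vector at this point. The group $V$ only relabels the points, and the last factor of $G$ changes the sign of the vector. We obtain a map
\begin{equation}\label{eq:cycle}
EG\times_GX(\m)\longrightarrow P_n(\R^d)
\end{equation}
which pulls the tautological line bundle back to the line bundle of $\sigma$.

We now express the Euler class of $U_0$ in terms of the others.

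\begin{lemma}\label{lem:tower}
There are unit multiples $\tau_v$ of $e(U_v)$ in $D$, for $v\in I$, with the following property. Define
\begin{equation}\label{eq:tower}
y_{l,a_l}=x\,,\qquad y_{l,i-1}=y_{l,i}\,(y_{l,i}-\tau_{l,i})\,,\qquad z=\prod_ly_{l,0}\,.
\end{equation}
Then $z$ is a unit multiple of $e(U_0)$. Moreover $\ord(\tau_v)=w_v$, and the leading forms of $x$ and of the $\tau_v$ are a regular sequence in $\gr D$.
\end{lemma}

\begin{proof}
We construct $\tau_{l,i}$ by descending induction on $i$, in such a way that $e(\sigma W_{l,i})$ is a unit multiple of $y_{l,i}$. This is true for $i=a_l$. Suppose that $e(\sigma W_{l,i})=\varepsilon\,y_{l,i}$ with $\varepsilon$ a unit, and put
$$\tau_{l,i}=\varepsilon^{-1}e(t_{l,i}W_{l,i})=\varepsilon^{-1}e(U_{l,i})\,.$$
By Lemma~\ref{lem:difference}, $e(\sigma t_{l,i}W_{l,i})$ is a unit multiple of $y_{l,i}-\tau_{l,i}$. So $e(\sigma W_{l,i-1})=e(\sigma W_{l,i})\,e(\sigma t_{l,i}W_{l,i})$ is a unit multiple of $y_{l,i-1}$. The first assertion follows, since $e(U_0)=\prod_le(\sigma W_{l,0})$.

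The leading form of $\tau_{l,i}$ is the product of the $w_{l,i}$ linear forms corresponding to $t_{l,i}W_{l,i}$. Modulo the forms of the $t_{l,j}$ with $j>i$, it is a power of the form of $t_{l,i}$. Hence the $r$ forms $\bar x$ and $\bar\tau_v$ generate an ideal of finite codimension in $\gr D$, and they are a regular sequence.
\end{proof}

Let $J(\m)$ be the ideal of $D$ generated by $z^{m_0}$ and the $\tau_v^{m_v}$.

\begin{proposition}\label{prop:reduction}
There is a non-zero element $\eta\in D$, depending only on $n$, such that $\eta\,x^N\in J(\m)$ whenever $x^N$ vanishes in $E^0_G(X(\m))$.
\end{proposition}

\begin{proof}
Let $U'$ be the direct sum, over $(l,i)\in I$, of the spaces of real functions of mean zero on $V_l$. This representation depends only on $n$. It has no trivial summand, so $e(U')\neq0$ in $D$. The functions $g\mapsto|u_{l,i}(g)|^2-1$ define an equivariant map $T(\m)\to U'$ whose zero set is $X(\m)$. Therefore $e(U')$ vanishes on $T(\m)\setminus X(\m)$.

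If $x^N$ vanishes on $X(\m)$, it vanishes on an invariant tubular neighborhood of $X(\m)$. The product $x^Ne(U')$ then vanishes on $T(\m)$.

We have $z\equiv x^n$ modulo the $\tau_v$. So the $r$ generators of $J(\m)$ are a system of parameters of the regular ring $D$, and hence a regular sequence. By Lemma~\ref{lem:tower}, they are unit multiples of the Euler classes of the $r$ spheres. Lemma~\ref{lem:gysin} gives the result with $\eta=\omega^{3^r}e(U')$.
\end{proof}

\section{The height of the tautological class}\label{sec:height}

The aim of this section is the following statement.

\begin{proposition}\label{prop:height}
There is a constant $c_n$ with the following property. If $d\geq2$ and $(2n-\alpha(n))d\geq c_n\log d$, then there are a family $\m$ and an integer $N_0$ such that
$$2N_0\geq(2n-\alpha(n))\,d-c_n\log d\qquad\text{and}\qquad x^{N_0}\neq0\ \text{in}\ E^0_G(X(\m))\,.$$
\end{proposition}

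We first expand the inverse of $z^{m_0}$. For the moment, regard $x$ and the $\tau_v$ as indeterminates of weights $1$ and $w_v$, and define $y_{l,i}$ and $z$ by \eqref{eq:tower}. In the ring $\Z[x^{\pm1},\tau]/(\tau_v^{m_v})$, each $y_{l,i}$ is a power of $x$ plus a nilpotent element, so it is invertible. For $K\geq1$ we have
$$y_{l,i-1}^{-K}=\sum_{j\geq0}\binom{K-1+j}{j}\,\tau_{l,i}^{\,j}\;y_{l,i}^{-2K-j}\,.$$
By iteration,
\begin{equation}\label{eq:inverse}
z^{-m_0}=\sum_{\beta}C(\beta)\,\tau^\beta\,x^{-K(\beta)}\,,
\end{equation}
where $\beta=(\beta_v)_{v\in I}$ satisfies $0\leq\beta_v<m_v$, and
\begin{align*}
K_{l,0}(\beta)&=m_0\,,\qquad K_{l,i}(\beta)=2K_{l,i-1}(\beta)+\beta_{l,i}\,,\\
K(\beta)&=\sum_lK_{l,a_l}(\beta)=nm_0+\sum_{v\in I}w_v\beta_v\,,\\
C(\beta)&=\prod_{(l,i)\in I}\binom{K_{l,i-1}(\beta)-1+\beta_{l,i}}{\beta_{l,i}}\,.
\end{align*}

We choose the parameters so that, among the terms that matter, a single coefficient has minimal $2$-adic valuation. With $\eta$ as in Proposition~\ref{prop:reduction}, put
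$$\rho=1+\ord(\eta)+\ord(2)\,\lceil r\log(nd)\rceil\,.$$
Let $q$ be the least power of $2$ with $q\geq n^2\rho$, and let $Q=4^{a+1}q$. Then $Q\leq c'_n\log d$ for a constant $c'_n$ depending only on $n$. Assume that $\lfloor d/2\rfloor\geq Q$, and let $\mu\geq0$ be the integer such that
$$(\mu+1)Q\leq\lfloor d/2\rfloor<(\mu+2)Q\,.$$
Finally, set
$$m_0=\mu Q+q\,,\qquad\gamma_{l,i}=\mu Q+2\cdot4^{i-1}q\,,\qquad m_v=\gamma_v+\rho\,,\qquad N_0=K(\gamma)-\rho\,.$$
The integers $m_0$ and $m_v$ are at most $(\mu+1)Q\leq d/2$. An induction on $i$ gives
\begin{equation}\label{eq:K}
K_{l,i}(\gamma)=(2^{i+1}-1)\,\mu Q+4^iq\,.
\end{equation}

We denote by $\nu$ the $2$-adic valuation. By Kummer's theorem, $\nu\binom{A+B}{B}$ is the number of carries in the binary addition of $A$ and $B$.

\begin{lemma}\label{lem:digits}
Let $h=\nu(C(\gamma))$. Then $h\leq r\log(nd)$. If $\beta\neq\gamma$ satisfies $0\leq\beta_v<m_v$ for all $v$ and $K(\beta)>N_0$, then $\nu(C(\beta))>h$.
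\end{lemma}

\begin{proof}
Let $\beta$ satisfy these inequalities, the case $\beta=\gamma$ being allowed, and write $\delta=\beta-\gamma$. We have $\delta_v<\rho$ for all $v$, and $\sum_vw_v\delta_v>-\rho$. Since $\sum_vw_v=n-\alpha(n)<n$, this forces $|\delta_v|<n\rho\leq q$. Hence the differences
$$\Delta_{l,i}=K_{l,i}(\beta)-K_{l,i}(\gamma)=\sum_{j\leq i}2^{i-j}\delta_{l,j}$$
satisfy $|\Delta_{l,i}|<n^2\rho\leq q$. By \eqref{eq:K}, we can write
$$K_{l,i-1}(\beta)-1=(2^i-1)\,\mu Q+A_{l,i}\,,\qquad\beta_{l,i}=\mu Q+B_{l,i}\,,$$
where
$$A_{l,i}=4^{i-1}q-1+\Delta_{l,i-1}\,,\qquad B_{l,i}=2\cdot4^{i-1}q+\delta_{l,i}\,.$$
These two integers are non-negative and their sum is less than $Q$. So no carry crosses the position of $Q$, and
$$\nu(C(\beta))=\sum_{(l,i)\in I}\nu\binom{2^i\mu}{\mu}+\sum_{(l,i)\in I}\nu\binom{A_{l,i}+B_{l,i}}{B_{l,i}}\,.$$

If $\beta=\gamma$, the binary digits of $A_{l,i}$ and $B_{l,i}$ are disjoint, and the second sum is zero. Thus $h$ is equal to the first sum. It has $r-1$ terms, each at most $\log(nd)$.

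If $\beta\neq\gamma$, choose $l$ and a minimal $i$ with $\delta_{l,i}\neq0$. Then $\Delta_{l,i-1}=0$, so that $A_{l,i}\equiv-1$ modulo $q$. On the other hand, $B_{l,i}\not\equiv0$ modulo $q$. Their addition has a carry, and the second sum is positive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Take $c_n=2n(4c'_n+1)$. If $\lfloor d/2\rfloor<Q$, then $(2n-\alpha(n))d<c_n\log d$, which is excluded. So the above choices can be made. By \eqref{eq:K}, and since $q\geq\rho$,
\begin{align*}
2N_0&\geq2\,(2n-\alpha(n))\,\mu Q\geq(2n-\alpha(n))(d-4Q-1)\\
&\geq(2n-\alpha(n))\,d-c_n\log d\,.
\end{align*}

Suppose that $x^{N_0}$ vanishes in $E^0_G(X(\m))$. By Proposition~\ref{prop:reduction}, $\eta\,x^{N_0}\in J(\m)$. Choose an integer $\Lambda$ greater than $\rho$ and than all the $K(\beta)$ in \eqref{eq:inverse}, and consider the homogeneous polynomial
$$\Theta=\sum_\beta C(\beta)\,\tau^\beta\,x^{\Lambda-K(\beta)}\in\Z[x,\tau]\,.$$
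By \eqref{eq:inverse}, $z^{m_0}\Theta\equiv x^\Lambda$ modulo the $\tau_v^{m_v}$. This congruence between integer polynomials holds in $D$. Putting $\Phi=x^{N_0}\Theta$, we deduce that
\begin{equation}\label{eq:member}
\eta\,\Phi\in(x^\Lambda,\ \tau_v^{m_v}:v\in I)\,D\,.
\end{equation}

The terms of $\Phi$ with $K(\beta)\leq N_0$ are divisible by $x^\Lambda$. Lemma~\ref{lem:digits} applies to the other terms and gives, in $\Z[x,\tau]$,
$$\Phi\equiv2^h\,x^{\Lambda-\rho}\,\tau^\gamma\quad\text{modulo}\quad(2^{h+1},\ x^\Lambda,\ \tau_v^{\gamma_v+\rho}:v\in I)\,.$$
It also gives $\ord(\eta)+h\ord(2)<\rho$. By Lemma~\ref{lem:tower}, the elements $x$ and $\tau_v$ satisfy the hypothesis of Lemma~\ref{lem:leading}. The conclusion of that lemma contradicts \eqref{eq:member}.
\end{proof}

\begin{remark}
For $n=2$ the height is $r=2$, and $z=x(x-\tau)$. The coefficients $C(\beta)$ are then single binomial coefficients, as in \cite{Da}. For $n=2^a$, each doubling of the number of points adds one binomial factor, one sphere, and one unit to the height of $E$.
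\end{remark}

\section{Immersions of $C_n(M)$}\label{sec:immersion}

\begin{proof}[Proof of Theorem~\ref{thm:immersion}, first assertion]
A chart of $M$ identifies $C_n(\R^d)$ with an open subset of $C_n(M)$, so we may take $M=\R^d$. Let $f\colon C_n(\R^d)\to\R^N$ be a topological immersion, and suppose that $N\leq(2n-\alpha(n))d-c_n\log d$. Take $\m$ and $N_0$ as in Proposition~\ref{prop:height}. Then $N\leq2N_0$.

The space $X(\m)$ is compact. Hence, for $\varepsilon>0$ small enough and for every $u\in X(\m)$, the configurations $[p_u+\varepsilon u_0]$ and $[p_u-\varepsilon u_0]$ are defined, are distinct, and lie in an open set on which $f$ is injective. The map
$$u\longmapsto f[p_u+\varepsilon u_0]-f[p_u-\varepsilon u_0]\in\R^N\subset\C^{N_0}$$
has no zero. It is invariant under $V$ and odd in $u_0$. It is therefore a nowhere vanishing equivariant section of $\sigma\otimes\C^{N_0}$ over $X(\m)$. This gives $x^{N_0}=0$ in $E^0_G(X(\m))$, a contradiction.
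\end{proof}

The second assertion rests on a transfer for the stable cohomotopy Euler class, an argument used by M.~Crabb in \cite{Cr}. We need two known facts.
\begin{itemize}
\item[---] The space $C_n(\R^d)$ has the homotopy type of a finite complex of dimension $(n-1)(d-1)$; see \cite{BZ}.
\item[---] Consider a fibration with $(g-1)$-connected fibre $L$, over a finite complex $B$ of dimension at most $2g-1$. It has a section if and only if its stable cohomotopy Euler class vanishes \cite[Section 3]{KlW}. This class is natural, and lies in the cohomology of $B$ in degree $0$ with coefficients in the fibrewise suspension spectrum of the unreduced suspension of $L$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:immersion}, second assertion]
We may assume $n\geq2$. Let $B=C_n(\R^d)$, and let $g$ be the least odd integer greater than $(n-\alpha(n))(d-1)$. Then $g\geq3$ and $nd+g\leq(2n-\alpha(n))d+1$. By Hirsch's theorem \cite{Hi}, it is enough to lift the stable normal bundle $B\to BO$ to $BO(g)$.

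A lift is a section of a fibration over $B$ with fibre $L=O/O(g)$, which is $(g-1)$-connected. Since $2\alpha(n)\leq n+1$, we have $(n-1)(d-1)\leq2g-1$. So the Euler class is the only obstruction. As $g$ is odd, the reduced homology of $L$ with coefficients in $\Z[1/2]$ vanishes in degrees at most $2g$. The stable homotopy groups of $L$ in this range are thus finite $2$-groups. By the Atiyah--Hirzebruch spectral sequence, the Euler class lies in a finite $2$-group.

Consider the covering
$$B'=F(\R^d,n)\Big/\prod_l\Sigma_{2^{a_l}}\longrightarrow B\,.$$
Its degree is odd. Restriction to $B'$ followed by the transfer is multiplication by an element of the stable cohomotopy ring $\pi^0(B)$. This element is the sum of the degree and of a nilpotent element. Hence restriction is injective on the group that contains the Euler class.

Now $B'$ is an open subset of $\prod_lC_{2^{a_l}}(\R^d)$, and this product has the homotopy type of a complex of dimension $(n-\alpha(n))(d-1)<g$. The stable normal bundle of the product lifts to $BO(g)$, and so does that of $B'$. The Euler class therefore vanishes on $B'$, and consequently on $B$.
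\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Compose \eqref{eq:cycle} with the inclusion $P_n(\R^d)\subset P_n(M)$ given by a chart, and apply the orientation $MU\to E$. The class $x\in MU^2(P_n(M))$ is sent, up to the periodicity, to $x\in E^0_G(X(\m))$. The non-vanishing follows from Proposition~\ref{prop:height}.

If $2N>(2n-\alpha(n))d$, then $C_n(\R^d)$ has a smooth immersion in $\R^{2N}$. Its differential embeds the tautological line bundle $\lambda$ of $P_n(\R^d)$ in a trivial bundle of rank $2N$. So $\lambda\otimes\C^N$ has a nowhere vanishing section, and $x^N=0$.
\end{proof}

\section{Regular maps and symmetric products}\label{sec:regular}

To a continuous map $f\colon M\to\R^N$ we associate
$$f_n\colon M^n/\Sigma_n\longrightarrow\R^N\,,\qquad f_n[y_1,\ldots,y_n]=f(y_1)+\cdots+f(y_n)\,.$$
Recall that $C_n(M)$ is an open subset of $M^n/\Sigma_n$.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
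Let $f$ be $k$-regular and let $n=\lfloor k/2\rfloor$. Two distinct points of $M^n/\Sigma_n$ with the same image under $f_n$ would give a non-trivial linear relation between the images of at most $2n\leq k$ points of $M$. Hence $f_n$ is injective. Theorem~\ref{thm:immersion} gives $N>(2n-\alpha(n))d-c_n\log d$. Whether $k=2n$ or $k=2n+1$, one has $2n-\alpha(n)=k-\alpha(k)$.

When $k$ is a power of $2$, this lower bound and the upper bound \eqref{eq:upper} have the same leading term $(k-1)d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:others}]
In each case we produce a topological immersion of $C_n(M)$ in $\R^N$ and apply Theorem~\ref{thm:immersion}. In the first case, we restrict the given injection.

Let $f$ be an $n$-neighborly embedding, and let $\xi,\xi'\in C_n(M)$ satisfy $f_n(\xi)=f_n(\xi')$. Choose an affine function that vanishes on $f(\xi)$ and is positive on the rest of $f(M)$. Its sum over $f(\xi')$ equals its sum over $f(\xi)$, which is zero. Thus $\xi'\subset\xi$, and $f_n$ is injective on $C_n(M)$.

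If $f$ is $n$-skew, the images of the differentials of $f$ at $n$ distinct points are in direct sum. So $f_n$ is a smooth immersion of $C_n(M)$.

Finally, by \eqref{eq:upper} there is a $2n$-regular map $f\colon\R^d\to\R^{(2n-1)(d+1)}$. As in the previous proof, $f_n$ is injective on $(\R^d)^n/\Sigma_n$. When $n$ is a power of $2$, this matches the lower bound up to $O(\log d)$.
\end{proof}

\end{document}
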